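\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bL}{\mathbf{L}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Shape constraints and the computational complexity\\ of generalised additive index models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask which shape constraints allow an additive index model to be estimated without a search that is exponential in the number $d$ of covariates. Fix the number of indices, and let the design be any unknown log-concave distribution. If the ridge functions are all convex or all concave, we show that a regression tree with oblique splits attains squared error $\epsilon$ from polynomially many observations, in time polynomial in $d$ and quasi-polynomial in $1/\epsilon$. The result covers all convex multi-index models and the usual canonical links. For Lipschitz convex models with an identifiability margin, the index space can be estimated in time polynomial in both $d$ and $1/\epsilon$. With two or more indices, every other choice of monotonicity, convexity and concavity constraints is intractable, even for a Gaussian design, under a standard type of hardness assumption for lattice problems.
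\end{abstract}

\section{Introduction}

Index models describe a high-dimensional regression through a few linear combinations of the covariates. Suppose that we observe independent copies of a pair $(X,Y)$ in $\R^d\times\R$. In a generalised additive index model, the mean function $h(x)=\E(Y|X=x)$ satisfies
\begin{equation}\label{Eq:gaim}
g\bigl(h(x)\bigr)=f(x)=f_1(\alpha_1^Tx)+\ldots+f_m(\alpha_m^Tx)+c,
\end{equation}
where $g$ is a link function, and the indices $\alpha_j$ and ridge functions $f_j$ are unknown. Chen and Samworth (2016) proposed to replace smoothness assumptions on each $f_j$ by one of the constraints in Table~\ref{Tab:shape}. The labels form a \emph{shape vector} $\bL_m=(l_1,\ldots,l_m)$.

\begin{table}[ht]
\centering
\begin{tabular}{l|ccc}\hline
 & no monotonicity imposed & increasing & decreasing\\\hline
no curvature imposed & -- & 2 & 3\\
convex & 4 & 5 & 6\\
concave & 7 & 8 & 9\\\hline
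\end{tabular}
\caption{Labels of the shape constraints. Label 1 denotes a linear function.}\label{Tab:shape}
\end{table}

They proved consistency of a likelihood-based estimator. To prevent it from interpolating the data, they had to restrict the index matrix unless $\bL_m$ belongs to
\[
\mathcal{L}_m=\{1,\ldots,9\}\ \text{ for } m=1,\qquad \mathcal{L}_m=\{1,4,5,6\}^m\cup\{1,7,8,9\}^m\ \text{ for } m\ge2.
\]
Their aim was to avoid the curse of dimensionality. However, the indices are found by random search, and a random direction lies within a small fixed angle of $\alpha_j$ with probability exponentially small in $d$.

In this paper, we show that the same set $\mathcal{L}_m$ decides whether the computational curse can be avoided. In Section~\ref{Sec:main} we prove that, when $\bL_m\in\mathcal{L}_m$, the mean function can be estimated in time polynomial in $d$ under every log-concave design (Theorem~\ref{Thm:tree}). The exponent depends only on $m$, and the design is not known to the algorithm. Theorem~\ref{Thm:space} treats the index space. Section~\ref{Sec:hard} shows that no such guarantee is possible when $\bL_m\notin\mathcal{L}_m$, unless worst-case lattice problems are easy. The algorithm is described in Section~\ref{Sec:compute}, and all proofs are in the Appendix.

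There is a large literature on estimating index models; see Bruna and Hsu (2025) for a survey. Inverse regression and Hessian methods (Li, 1991, 1992) need linearity conditions on the design. Local methods such as that of Hristache \emph{et al.}\ (2001) avoid these, but start from a $d$-dimensional smoother. A single monotone Lipschitz index can be learned efficiently for general bounded designs (Kalai and Sastry, 2009; Kakade \emph{et al.}, 2011). With several indices, the efficient algorithms are mainly for Gaussian designs. They cover convex sets (Vempala, 2010b), broad classes of multi-index models (Diakonikolas \emph{et al.}, 2025) and, very recently, positive combinations of arbitrarily many bias-free rectified linear units (Zheng, 2026; Diakonikolas \emph{et al.}, 2026). For log-concave designs, the closest results are of two kinds. Vempala (2010a) learns an intersection of a fixed number of halfspaces in polynomial time from noiseless labels. Polynomial regression tolerates noise, but its cost is a power of $d$ that grows as the target error decreases (Kane, Klivans and Meka, 2013; Chandrasekaran \emph{et al.}, 2024). We know of no earlier algorithm for noisy convex multi-index models under a general log-concave design in which this power is independent of the accuracy.

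Our proofs borrow several ideas. The square-root potential in Lemma~\ref{Lem:potential} is modelled on the analysis of classification trees by Kearns and Mansour (1999). Cattaneo, Chandak and Klusowski (2024) analyse oblique regression trees given a good search over directions. Li and Liu (2022) combine the polynomials~\eqref{Eq:appell} with a Poincar\'e inequality to cluster mixtures, and spectral truncation of tensors appears in de la Vega \emph{et al.}\ (2005). The refinement step in Theorem~\ref{Thm:space} follows the structure-adaptive idea of Hristache \emph{et al.}\ (2001). The reduction in Theorem~\ref{Thm:hard} adapts that of Song, Zadik and Bruna (2021).

\section{Index models with a log-concave design}\label{Sec:main}

\subsection{Estimation of the mean function}

We work under the following assumptions.
\begin{enumerate}
\item[\textbf{(A.1)}] The observations are independent copies of $(X,Y)$, and the law $P$ of $X$ has a log-concave Lebesgue density on $\R^d$.
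\item[\textbf{(A.2)}] $\E Y^4\le1$.
\item[\textbf{(A.3)}] $h(x)=H(A^Tx)$, where $A\in\R^{d\times m}$ and $H$ is a real function on a convex set that contains $A^TX$ almost surely. For some $a\in\R$ and $b\neq0$, the function $\tilde H=a+bH$ is of one of three types:
\begin{enumerate}
\item[(i)] $\tilde H$ is convex;
\item[(ii)] $\tilde H\ge0$, and $1/\tilde H$ is convex with values in $(0,\infty]$;
\item[(iii)] $m=1$, and $\tilde H$ is monotone.
\end{enumerate}
\end{enumerate}
Assumption \textbf{(A.2)} fixes the scale. We assume nothing about the rank or conditioning of $A$, or about the smoothness of $H$, and the errors may depend on $X$. Running times count operations on real numbers, with a singular value decomposition counted at polynomial cost.

\begin{thm}\label{Thm:tree}
For every $m$ there are a constant $C=C(m)$ and an algorithm with the following property. Assume \textbf{(A.1)}--\textbf{(A.3)}, and let $\epsilon\in(0,1/2)$. The algorithm uses at most $(d/\epsilon)^C$ observations and at most
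\[
(d/\epsilon)^C\exp\bigl\{\log^C(2/\epsilon)\bigr\}
\]
operations. It returns a function $\hat h$, constant on each cell of a partition of $\R^d$ into at most $\epsilon^{-C}$ polyhedra, such that $\int(\hat h-h)^2\,dP\le\epsilon$ with probability at least $1-\epsilon$.
\end{thm}

\begin{cor}\label{Cor:gaim}
Assume \textbf{(A.1)} and \textbf{(A.2)}. Theorem~\ref{Thm:tree} applies to model~\eqref{Eq:gaim} for every $\bL_m\in\mathcal{L}_m$, with the canonical link of the Gaussian, Poisson, Binomial or Gamma family.
\end{cor}

\noindent\textbf{Remarks}:
\begin{enumerate}
\item The algorithm is not given the design, the link or the shape vector. The running time is polynomial in $d$ whenever $\log(2/\epsilon)\le(\log d)^{1/C}$.
\item Type (ii) includes all log-concave functions, and hence indicators of convex sets. The theorem therefore also covers classification by a convex set in $m$ unknown directions, with labels flipped at random at a constant rate.
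\item We do not know whether the quasi-polynomial factor can be removed in general. The constant $C(m)$ comes from a compactness argument, and the resulting rate is far from minimax. The theorem is about what is computationally possible, and we do not propose the algorithm for practical use.
\end{enumerate}

\subsection{Estimation of the index space}

Write $\Pi_S$ for the orthogonal projection onto a subspace $S$, and $\Pi_S^\perp=I-\Pi_S$. Norms of vectors are Euclidean, and norms of matrices are operator norms. A random vector is \emph{isotropic} if it has mean zero and identity covariance. We add two conditions.
\begin{enumerate}
\item[\textbf{(B.1)}] $X$ is isotropic, $h$ is convex and 1-Lipschitz on $\R^d$, and $h=h\circ\Pi_V$ for a subspace $V$ of dimension $m$.
\item[\textbf{(B.2)}] For some known $\lambda\in(0,1)$, we have $\E|w^T\nabla h(X)|\ge\lambda$ for every unit vector $w\in V$.
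\end{enumerate}
Condition \textbf{(B.2)} holds for some $\lambda>0$ as soon as $V$ is the smallest subspace containing the gradients of $h$ almost surely.

\begin{thm}\label{Thm:space}
Assume \textbf{(A.1)}, \textbf{(A.2)}, \textbf{(B.1)} and \textbf{(B.2)}, and let $\epsilon\in(0,1/2)$. For some $C=C(m)$, there is an algorithm that uses at most $\{d/(\epsilon\lambda)\}^C$ observations and $(d/\epsilon)^C\exp\{\log^C(4/\lambda)\}$ operations, and returns an $m$-dimensional subspace $\hat V$ such that $\|\Pi_{\hat V}-\Pi_V\|\le\epsilon$ with probability at least $1-\epsilon$.
\end{thm}

For a fixed margin, the index space is thus estimated at a polynomial rate in polynomial time, with exponents that depend only on $m$. The remaining search in~\eqref{Eq:gaim} is over $m\times m$ matrices.

\section{Intractable shape vectors}\label{Sec:hard}

We now take the identity link and independent Gaussian errors, subject to \textbf{(A.2)}. Call a class of models \emph{tractable} if some algorithm, given $(d/\epsilon)^{O(1)}$ observations, returns $\hat h$ with $\int(\hat h-h)^2\,dP\le\epsilon$ with probability at least $2/3$, where both computing and evaluating $\hat h$ take time $\exp\{\log^{O(1)}(d/\epsilon)\}$.

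\begin{thm}\label{Thm:hard}
Suppose that one of the following classes of additive index models is tractable:
\begin{enumerate}
\item[(a)] $X$ is standard Gaussian, and $m\ge2$ and $\bL_m\notin\mathcal{L}_m$ are fixed;
\item[(b)] $X$ is standard Gaussian, $m=d$, the indices are orthonormal and the ridge functions are convex;
\item[(c)] $m=2$, the ridge functions are convex, and $X$ lists the monomials of degrees one and two in a standard Gaussian vector.
\end{enumerate}
Then the lattice problems $\mathrm{GapSVP}$ and $\mathrm{SIVP}$, with some polynomial approximation factor, can be solved in quantum quasi-polynomial time.
\end{thm}

\noindent\textbf{Remarks}:
\begin{enumerate}
\item If no such lattice algorithms exist, then Corollary~\ref{Cor:gaim} and part (a) give a dichotomy: \emph{model~\eqref{Eq:gaim} is tractable over log-concave designs if and only if $\bL_m\in\mathcal{L}_m$.}
\item When some label is 2 or 3, the hard models have orthogonal indices, so conditioning assumptions on the index matrix do not help. When convex and concave labels are mixed, our construction uses two parallel indices.
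\item Parts (b) and (c) show that Theorem~\ref{Thm:tree} needs both the dependence of $C$ on $m$ and some assumption on the design.
\end{enumerate}

\section{Computational aspects}\label{Sec:compute}

For a log-concave random vector $Z$, define symmetric tensor-valued polynomials $P_t=P_t^Z$ by
\begin{equation}\label{Eq:appell}
\frac{e^{\theta^Tz}}{\E e^{\theta^TZ}}=\sum_{t\ge0}\frac{\langle P_t(z),\theta^{\otimes t}\rangle}{t!}
\end{equation}
for small $\theta$. These are the Appell polynomials of $Z$. Write $\Sym$ for symmetrisation. Comparing coefficients gives
\begin{equation}\label{Eq:rec}
z^{\otimes t}=\sum_{j=0}^t\binom tj\Sym\bigl(P_j(z)\otimes\E Z^{\otimes(t-j)}\bigr),
\end{equation}
and, for $t\ge1$, any matrix $B$ and any vector $b$,
\begin{equation}\label{Eq:props}
\E P_t(Z)=0,\qquad \frac{\partial P_t}{\partial z_i}=t\Sym(e_i\otimes P_{t-1}),\qquad P_t^{BZ+b}(Bz+b)=B^{\otimes t}P_t^Z(z).
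\end{equation}
By~\eqref{Eq:rec}, the tensors $T_t=\E\{YP_t(Z)\}$ can be computed recursively from the moments $\E(YZ^{\otimes j})$ and $\E Z^{\otimes j}$ with $j\le t$.

The algorithm is given in Table~\ref{Tab:code}. It uses the degree $D=D(m)$ of Lemma~\ref{Lem:degree}, together with
\[
\tau=(\epsilon/C_2)^{C_2},\quad R=\log(1/\tau),\quad K(k)=\min\bigl\{k,\lceil C_1R^{2D}\log^D(2k)\rceil\bigr\},\quad N=(d/\tau)^{C_3}.
\]
The constants $C_1,C_2,C_3$ depend only on $m$ and are chosen large in that order. Each step that uses data draws a fresh block of $N$ observations and keeps those in the current cell. The algorithm aborts if a step is undefined or if more than $8\tau^{-5}$ cells are created.

\begin{table}[ht]
\begin{tabular}{lp{12cm}}\hline
\textbf{Step 1}: & \textbf{Initialisation}: start from the cell $\R^d$, and apply Steps 2--7 to each cell $\Omega$ that is created.\\
\textbf{Step 2}: & \textbf{Stopping}: if the empirical probability of $\Omega$ is below $\tau$, declare it a leaf and assign to it the average response.\\
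\textbf{Step 3}: & \textbf{Standardisation}: set $Z=\hat\Sigma^{-1/2}(X-\hat\mu)$, using the sample mean and covariance in $\Omega$.\\
\textbf{Step 4}: & \textbf{Tensors}: compute plug-in estimates $\hat T_1,\ldots,\hat T_D$ for the law of $(Z,Y)$ given $X\in\Omega$.\\
\textbf{Step 5}: & \textbf{Dimension reduction}: for each $t\le D$, start from $S=\R^d$ and do the following twice. With $k=\dim S$, view $\Pi_S^{\otimes t}\hat T_t$ as a $k\times k^{t-1}$ matrix, and replace $S$ by the span of its top $K(k)$ left singular vectors.\\
\textbf{Step 6}: & \textbf{Direction search}: let $u_t$ maximise $|\langle\hat T_t,u^{\otimes t}\rangle|$ over a net of the unit sphere of $S$ with small constant mesh.\\
\textbf{Step 7}: & \textbf{Split}: for a halfspace $\{u_t^TZ>b\}$, let $\hat p$ be the smaller of the empirical proportions on its two sides, and let $\hat\Delta$ be the absolute empirical covariance of its indicator with $Y$. Split $\Omega$ using the pair $(t,b)$ that maximises $\hat\Delta/\hat p^{1/8}$ subject to $\hat p\ge\tau^4$.\\\hline
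\end{tabular}
\caption{Pseudo-code of the tree algorithm}\label{Tab:code}
\end{table}

Three features make this work.
\begin{enumerate}
\item[(a)] \textbf{Bounded degree}. Cutting by a hyperplane preserves both log-concavity and the shape constraint. In every cell, the constraint makes a fixed fraction of the variation of $h$ visible to polynomials of degree $D$, however small that variation is.
\item[(b)] \textbf{Two rounds of reduction}. A Poincar\'e inequality bounds the Frobenius norm of $T_t$, so few directions matter. After one round the dimension is polylogarithmic in $d$. The marginal is again log-concave, so a second round makes it polynomial in $\log\log d$. Step~6 is the only source of the quasi-polynomial factor.
\item[(c)] \textbf{Unbalanced splits}. The variation of $h$ may sit far in the tails, in which case a split can achieve little. Such a split also uses little of the data. The criterion in Step~7 balances these effects and keeps the sample size polynomial.
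\end{enumerate}

\section{Appendix}

Throughout, $c$ and $C$ are positive constants that depend only on $m$ and may change from line to line, and $\tau$ is smaller than such a constant. Log-concavity is preserved by affine maps, marginalisation and restriction to convex sets. We use three further published results.
\begin{enumerate}
\item[\textbf{(F.1)}] An isotropic log-concave density $\varphi$ on $\R^k$ satisfies $\varphi(u)\le C_ke^{-c_k\|u\|}$, and $\varphi\ge c_k$ on a ball of radius $r_k>0$ about the origin. If $k=1$, then $\varphi\le1$. See Lov\'asz and Vempala (2007, Section~5).
\item[\textbf{(F.2)}] If $Z$ is log-concave in $\R^k$ and $q$ is smooth, then $\Var q(Z)\le C\log(2k)\,\|\Cov Z\|\,\E\|\nabla q(Z)\|^2$, with $C$ universal (Klartag, 2023).
\item[\textbf{(F.3)}] If $Z$ is log-concave and $q$ is a polynomial of degree at most $t$, then $\|q(Z)\|_s\le(Cs)^t\|q(Z)\|_2$ for $s\ge2$, with $C$ universal (Carbery and Wright, 2001).
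\end{enumerate}
For a cell $\Omega$, write $\P_\Omega$ and $\E_\Omega$ for probability and expectation given $X\in\Omega$, and set
\[
v(\Omega)=\E_\Omega|h-\E_\Omega h|.
\]
For a split of $\Omega$ into $\Omega_1$ and $\Omega_2$, set
\[
p=\min_i\P_\Omega(\Omega_i),\qquad \Delta=\bigl|\E_\Omega\{(h-\E_\Omega h)\mathbf 1_{\Omega_1}\}\bigr|.
\]

\subsection{Shape constraints force a signal of bounded degree}

\begin{lem}\label{Lem:interior}
There is $\theta=\theta(m)>0$ with the following property. Let $U$ be isotropic and log-concave in $\R^k$, where $k\le m$. Let $\psi$ be convex, with values in $(-\infty,\infty]$, on a convex set containing $U$ almost surely. If $\P(|\psi(U)|>\kappa)\le\theta$, then $|\psi(0)|\le3\kappa$, and every subgradient of $\psi$ at $0$ has norm at most $C\kappa$. In particular, $\psi(u)\ge-C\kappa(1+\|u\|)$.
\end{lem}
\begin{proof}
Let $B_s$ be the ball of radius $s$ about the origin, and let $r=r_k$. By \textbf{(F.1)}, we can choose $\theta$ so that the set $\{u\in B_r:|\psi(u)|>\kappa\}$ has at most a third of the volume of $B_{r/4}$. For $x\in B_{r/2}$, there is then $y\in B_{r/4}$ with $\psi(x\pm y)\le\kappa$, so $\psi(x)\le\kappa$. There is also $y\in B_{r/4}$ with $-\kappa\le\psi(y)\le\{\psi(0)+\psi(2y)\}/2$, so $\psi(0)\ge-3\kappa$. A subgradient $b$ at $0$ therefore satisfies $\|b\|r/2\le4\kappa$.
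\end{proof}

\begin{lem}\label{Lem:degree}
There are $D=D(m)$ and $c>0$ with the following property. Let $U$ be isotropic and log-concave in $\R^k$, where $k\le m$, and let $H$ be as in \textbf{(A.3)} with $\E H(U)^2<\infty$. Put $v=\E|H(U)-\E H(U)|$. Then $|\Cov(H(U),q(U))|\ge cv$ for some monomial $q$ of degree at most $D$.
\end{lem}
\begin{proof}
We may assume that $H=\tilde H$ and $v>0$. For type (iii), take $H$ increasing, and let $F$ be the distribution function of $U$. As the density is at most one, $\E(U|U>t)-\E(U|U\le t)\ge1/2$. Hence
\[
\Cov(H(U),U)=\int\Cov(\mathbf 1_{\{U>t\}},U)\,dH(t)\ge\frac12\int F(1-F)\,dH\ge\frac v4.
\]

Suppose that the lemma fails for type (i) or (ii). Then there is a sequence $(U_n,H_n)$, of one type and in one dimension $k$, such that the signed measures
\[
s_n(du)=v_n^{-1}\{H_n(u)-\E H_n(U_n)\}\varphi_n(u)\,du
\]
have all moments of degree at most $n$ bounded by $1/n$ in absolute value. Here $\varphi_n$ is the density of $U_n$. The parts $s_n^+$ and $s_n^-$ each have mass $1/2$. One is carried by a convex level set $G_n$ of $H_n$, and the other by its complement.

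We claim that, along a subsequence, one of the two parts can be written as $\sigma_n=\sigma_n'+\sigma_n''$. Here $\sigma_n'$ has density at most $Me^{-c\|u\|}$, with $M$ independent of $n$, and all absolute moments of $\sigma_n''$, including its mass, tend to zero.

For type (i), Markov's inequality and Lemma~\ref{Lem:interior} give $H_n-\E H_n(U_n)\ge-Cv_n(1+\|u\|)$. So we take $\sigma_n=s_n^-$ and $\sigma_n''=0$.

For type (ii), normalise so that $\E H_n(U_n)=1$. Then $s_n^-$ has density at most $\varphi_n/v_n$, which proves the claim unless $v_n\to0$. If $v_n\to0$, Lemma~\ref{Lem:interior} applied to $1/H_n-1$ gives $1/H_n\ge1-Cv_n(1+\|u\|)$. Therefore $H_n-1\le Cv_n(1+\|u\|)$ for $\|u\|\le c/v_n$. Moreover, for each $j\ge0$,
\[
\int_{\|u\|>c/v_n}\|u\|^{2j}\,ds_n^+\le\frac{v_n^2}{c^2}\int\|u\|^{2j+2}\,ds_n^+=\frac{v_n^2}{c^2}\Bigl\{\int\|u\|^{2j+2}\,ds_n^-+o(1)\Bigr\}=O(v_n).
\]
So the claim holds with $\sigma_n=s_n^+$.

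Along a further subsequence, $\sigma_n$ converges weakly, together with all its moments, to a measure $\sigma$ with exponential tails. Such a measure is determined by its moments. The other part $\tilde\sigma_n$ of $s_n$ has the same limiting moments, so it also converges weakly to $\sigma$. Hence the bounded Lipschitz distance between $\sigma_n$ and $\tilde\sigma_n$ tends to zero.

On the other hand, within a fixed ball, the volume of the $\delta$-neighbourhood of the boundary of a convex set tends to zero with $\delta$, uniformly over convex sets. So we can fix $\delta>0$ such that $\sigma_n$ gives mass at most $1/4$ to the $\delta$-neighbourhood of $\partial G_n$, for large $n$. Let $\chi_n$ be $1/\delta$ times the distance to whichever of $G_n$ and $G_n^c$ carries $\tilde\sigma_n$, truncated at one. Then $\int\chi_n\,d\tilde\sigma_n=0$ and $\int\chi_n\,d\sigma_n\ge1/4$. This is a contradiction.
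\end{proof}

\subsection{Finding a split}

\begin{lem}\label{Lem:frob}
Let $Z$ be log-concave in $\R^k$ with $\|\Cov Z\|\le2$. Let $\xi$ be a centred random variable on the same space, with $\E|\xi|=v$ and $\|\xi\|_2\le\tau^{-2}v$. Then, for $1\le t\le D$, the Frobenius norm satisfies
\[
\|\E\{\xi P_t(Z)\}\|_F\le CvR^t\log^{t/2}(2k).
\]
\end{lem}
\begin{proof}
Let $B$ be a symmetric tensor with $\|B\|_F=1$, and let $q=\langle B,P_t\rangle$. By~\eqref{Eq:props}, $\E q(Z)=0$ and $\partial_iq=t\langle B_i,P_{t-1}\rangle$, where the slices $B_i$ of $B$ satisfy $\sum_i\|B_i\|_F^2=1$. Induction on $t$ with \textbf{(F.2)} gives $\|q(Z)\|_2\le C\log^{t/2}(2k)$. Let $s=2R$, and let $s'$ be the conjugate exponent. Interpolation gives
\[
\|\xi\|_{s'}\le v(\|\xi\|_2/v)^{1/R}\le e^2v.
\]
By H\"older's inequality and \textbf{(F.3)}, $|\E\{\xi q(Z)\}|\le CvR^t\log^{t/2}(2k)$. Take the supremum over $B$.
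\end{proof}

\begin{prop}\label{Prop:split}
There is $c_1=c_1(m)\in(0,1]$ such that the following holds for every convex $\Omega$ with $P(\Omega)\ge\tau/2$. With probability at least $1-\tau^6$, Steps 3--7 produce a split with $p\ge\tau^4/2$ which, if $v(\Omega)\ge\tau$, also satisfies
\begin{equation}\label{Eq:good}
\Delta\ge c_1v(\Omega)\,p^{1/8}.
\end{equation}
These steps take at most $(d/\tau)^C\exp(R^C)$ operations.
\end{prop}
\begin{proof}
Write $v=v(\Omega)$, and note that $\E_\Omega Y^4\le2/\tau$.

\textbf{Part 1: Sampling errors}. If $C_3$ is large, the following three statements hold with the stated probability.
\begin{itemize}
\item We have $\|\E_\Omega Z\|\le1$, and the eigenvalues of $\Cov_\Omega Z$ lie in $[1/2,2]$. This follows from affine invariance, \textbf{(F.3)} and Chebyshev's inequality.
\item We have $\|\hat T_t-T_t\|_F\le\tau^2$ for $t\le D$. Indeed, each entry of $T_t$ is a polynomial of bounded degree and size in the moments $\E_\Omega q(Z)$ and $\E_\Omega\{Yq(Z)\}$, where $q$ is a monomial of degree at most $D$. The corresponding summands have second moments at most $C/\tau$.
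\item We have $|\hat p-p|\le\tau^5$ and $|\hat\Delta-\Delta|\le\tau^5$ for all $(t,b)$ in Step~7. This is the maximal inequality for half-lines with a square-integrable envelope, applied conditionally on the directions $u_t$.
\end{itemize}
In particular, the chosen split has $p\ge\tau^4/2$. From now on, assume that $v\ge\tau$.

\textbf{Part 2: Some tensor is large}. For a symmetric tensor $T$ of order $t$, let
\[
\|T\|_S=\max\{|\langle T,u^{\otimes t}\rangle|:u\in S,\ \|u\|\le1\}.
\]
Under $\P_\Omega$, the vector $A^TX$ is an affine image of an isotropic log-concave vector $U$ of dimension at most $m$. The types in \textbf{(A.3)} are preserved under affine maps, so Lemma~\ref{Lem:degree} applies.

Every monomial is a fixed linear combination of powers of linear forms. By~\eqref{Eq:rec} in one dimension, there are therefore a unit vector $\alpha$ and $1\le t\le D$ such that $|\E_\Omega\{hP_t^{\alpha^TU}(\alpha^TU)\}|\ge cv$. Now $\alpha^TU$ equals $\beta^TZ$ plus a constant, where $\|\beta\|\le\sqrt2$. So~\eqref{Eq:props} gives $\|\hat T_t\|_{\R^d}\ge c_0v$, for some $c_0=c_0(m)>0$. Fix this $t$.

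\textbf{Part 3: Dimension reduction}. Let $S$ be any subspace, of dimension $k$. By~\eqref{Eq:props}, $\Pi_S^{\otimes t}T_t$ is the tensor belonging to the log-concave vector $\Pi_SZ$. Also $\|h-\E_\Omega h\|_{L^2(\P_\Omega)}\le(2/\tau)^{1/4}\le\tau^{-2}v$. Lemma~\ref{Lem:frob} then yields
\[
\|\Pi_S^{\otimes t}\hat T_t\|_F\le CvR^t\log^{t/2}(2k).
\]
If $C_1$ is large, every singular value discarded in Step~5 is therefore at most $c_0v/(4D)$. Let $S'$ be the retained subspace. Replacing $u$ by $\Pi_{S'}u$ in one argument at a time shows that $\|\hat T_t\|_{S'}\ge\|\hat T_t\|_S-c_0v/4$. After two rounds, the norm is still at least $c_0v/2$.

By polarisation, a net with sufficiently small constant mesh attains half of this norm. Hence
\begin{equation}\label{Eq:dir}
|\langle T_t,u_t^{\otimes t}\rangle|\ge cv.
\end{equation}
Let $L=\log\log(16d)$. The dimension after one round is at most $K_1=CR^{2D}\log^D(2d)$, and after two rounds it is at most
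\[
K_2=CR^{2D}\log^D(2K_1)\le CR^{3D}L^D.
\]
Rounding a lattice gives a net in time $\exp(CK_2^2)\le\exp(CR^{12D}+CL^{4D})\le Cd\exp(R^C)$. All other steps take time polynomial in $d/\tau$.

\textbf{Part 4: The threshold}. Let $W=u_t^TZ$, and write $\Delta(b)$ and $p(b)$ for the quantities associated with $\{W>b\}$. The polynomial $q=P_t^W$ has bounded coefficients, and $p(b)\le Ce^{-c|b|}$. By~\eqref{Eq:dir} and Fubini's theorem,
\[
cv\le|\E_\Omega\{(h-\E_\Omega h)q(W)\}|\le\int|q'(b)|\Delta(b)\,db\le C\sup_{b:\,p(b)>0}\frac{\Delta(b)}{p(b)^{1/8}}.
\]
So some $b$ with $p(b)>0$ satisfies $\Delta(b)\ge cv\,p(b)^{1/8}$. The Cauchy--Schwarz inequality gives $\Delta(b)\le(2/\tau)^{1/4}p(b)^{1/2}$. Hence $p(b)\ge c\tau^{10/3}\ge2\tau^4$, and this threshold is admissible in Step~7. For admissible thresholds, $\hat\Delta/\hat p^{1/8}$ and $\Delta/p^{1/8}$ agree up to a factor of two and an additive error of $2\tau^4$. Since $v\ge\tau$, the chosen split satisfies~\eqref{Eq:good}.
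\end{proof}

\subsection{Proofs of Theorem~\ref{Thm:tree} and Corollary~\ref{Cor:gaim}}

Define the potential
\[
\Phi(\Omega)=\min_{a\in\R}\Bigl[\{\E_\Omega(h-a)_+\}^{1/2}+\{\E_\Omega(a-h)_+\}^{1/2}\Bigr].
\]
Taking $a=\E_\Omega h$, and using $\E_\Omega|h-a|\ge v(\Omega)/2$ for every $a$, we see that
\begin{equation}\label{Eq:phi}
v(\Omega)/2\le\Phi(\Omega)^2\le2v(\Omega).
\end{equation}

\begin{lem}\label{Lem:potential}
Let $\gamma=c_1^2/160$. If $v(\Omega)>0$ and a split with $p>0$ satisfies~\eqref{Eq:good}, then
\[
\sum_{i=1}^2P(\Omega_i)^{1-\gamma}\Phi(\Omega_i)\le P(\Omega)^{1-\gamma}\Phi(\Omega).
\]
\end{lem}
\begin{proof}
Write $\Phi=\Phi(\Omega)$ and $p_i=\P_\Omega(\Omega_i)$, with $p_1=p$. Let $a$ attain the minimum in $\Phi$. Put $x=\E_\Omega(h-a)_+$ and $y=\E_\Omega(a-h)_+$, and let $x_i,y_i$ be the same expectations on $\Omega_i$. Set $\phi_i=\sqrt{x_i}+\sqrt{y_i}$, so that $\Phi(\Omega_i)\le\phi_i\le\Phi/\sqrt{p_i}$.

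We have $\Delta\le p_1|x_1-x|+p_1|y_1-y|$. By symmetry, we may therefore assume that $\sum_ip_i|x_i-x|=2p_1|x_1-x|\ge\Delta$. The Cauchy--Schwarz inequality gives $\Delta^2\le4x\sum_ip_i(\sqrt{x_i}-\sqrt x)^2$. Using $x\le\Phi^2$, \eqref{Eq:good} and~\eqref{Eq:phi},
\[
\sqrt x-\sum_ip_i\sqrt{x_i}=\frac{\sum_ip_i(\sqrt{x_i}-\sqrt x)^2}{2\sqrt x}\ge\frac{\Delta^2}{8\Phi^3}\ge\frac{c_1^2}{32}p^{1/4}\Phi.
\]
Together with Jensen's inequality for $y$, this shows that $\sum_ip_i\phi_i\le(1-5\gamma p^{1/4})\Phi$. Finally, as $\gamma\le1/8$,
\[
\sum_i(p_i^{1-\gamma}-p_i)\phi_i\le\gamma\Phi\sum_ip_i^{3/8}\log(1/p_i)\le\gamma\Phi(3p^{1/4}+2p)\le5\gamma p^{1/4}\Phi.
\]
Add the last two inequalities and multiply by $P(\Omega)^{1-\gamma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:tree}]
Each cell is determined before its own blocks of data are drawn. So, with probability at least $1-C\tau$, the following hold for the first $8\tau^{-5}$ cells: every probability in Step~2 is estimated to within $\tau/2$, the conclusion of Proposition~\ref{Prop:split} holds at every split, and every leaf mean is estimated to within $\tau$. Then every split cell has probability at least $\tau/2$, and every leaf has probability between $\tau^5/4$ and $2\tau$. The tree thus has fewer than $8\tau^{-5}$ cells, and the bounds on sample size and time follow.

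For the analysis only, prune the tree at the first cell with $v(\Omega)<\tau$ on each branch. Every remaining split satisfies~\eqref{Eq:good}. By Lemma~\ref{Lem:potential}, the leaves of the pruned tree satisfy
\[
\sum_\Omega P(\Omega)^{1-\gamma}\Phi(\Omega)\le\Phi(\R^d)\le\sqrt2.
\]
Each of these leaves has $v(\Omega)<\tau$ or $P(\Omega)\le2\tau$. By~\eqref{Eq:phi},
\[
\sum_\Omega P(\Omega)v(\Omega)^{1/2}\le\tau^{1/2}+2(2\tau)^\gamma\le C\tau^\gamma.
\]
Let $\bar h$ be the conditional expectation of $h$ given the pruned partition. Since $\sum_\Omega P(\Omega)v(\Omega)^2\le1$, H\"older's inequality gives $\|h-\bar h\|_1=\sum_\Omega P(\Omega)v(\Omega)\le C\tau^{2\gamma/3}$. Also $\|h-\bar h\|_4\le2$, so $\|h-\bar h\|_2^2\le C\tau^{4\gamma/9}$.

The full partition is finer than the pruned one. The conditional expectation $h^*$ of $h$ given the full partition therefore satisfies
\begin{equation}\label{Eq:bias}
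\|h-h^*\|_2\le\tau^{\gamma/5}.
\end{equation}
As $\|\hat h-h^*\|_2\le\tau$, the theorem follows when $C_2$ is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:gaim}]
If $m=1$ and $f_1$ is monotone, we have type (iii). Otherwise $f$ is convex or concave.
\begin{itemize}
\item In the Gaussian family, $h=f$ or $-h$ is convex.
\item In the Poisson family, $h=e^f$ is convex if $f$ is convex, and $1/h=e^{-f}$ is convex if $f$ is concave.
\item In the Binomial family, $1/(1-h)=1+e^f$ is convex if $f$ is convex, and $1/h=1+e^{-f}$ is convex if $f$ is concave.
\item In the Gamma family, $f<0$. Then $h=-1/f$ is convex if $f$ is convex, and $1/h=-f$ is convex if $f$ is concave.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:space}}

Assume the conditions of the theorem. A \emph{tangent plane} of $h$ is an affine minorant that touches $h$. Its slope lies in $V$ and has norm at most one.

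\begin{lem}\label{Lem:deriv}
Let $S\supseteq V$ have dimension at most $2m$, and let $w\in S$ be a unit vector. If $\psi=\psi\circ\Pi_S$ and $|\psi(x+tw)-\psi(x)|\le\eta|t|$ for all $x$ and $t$, then
\[
\E|w^T\nabla h(X)|\le2\eta+C\|h-\psi\|_1^{1/2}.
\]
\end{lem}
\begin{proof}
The density $\varphi$ of $\Pi_SX$ is unimodal on lines. By \textbf{(F.1)}, it follows that $\int|\varphi(u+tw)-\varphi(u)|\,du\le C|t|$. For $t>0$, convexity gives
\[
|w^T\nabla h(x)|\le\sum_\pm|h(x\pm tw)-h(x)|/t.
\]
Each summand is at most one, and so at most $\eta+\min\{1,|h-\psi|(x)/t\}+\min\{1,|h-\psi|(x\pm tw)/t\}$. Taking expectations gives the bound $2\eta+4\|h-\psi\|_1/t+Ct$. Optimise over $t$.
\end{proof}

\begin{lem}\label{Lem:span}
Let $\mathcal G$ be a finite family of disjoint cells with total probability at least $1-\nu$, where $\nu\le c\lambda^4$. Suppose that each $\Omega\in\mathcal G$ has a tangent plane $\ell_\Omega$, with slope $b_\Omega$, such that $\E_\Omega(h-\ell_\Omega)\le\nu$. Then there are $\Omega_1,\ldots,\Omega_m\in\mathcal G$ with the following property. If $\|\hat b_i-b_{\Omega_i}\|\le c\lambda$ and $\dist(\hat b_i,V)\le\eta$ for all $i$, then the span $S$ of the $\hat b_i$ has dimension $m$ and $\|\Pi_S-\Pi_V\|\le C\eta/\lambda$.
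\end{lem}
\begin{proof}
Let $\psi=\max_{\Omega\in\mathcal G}\ell_\Omega$. Then $h-\psi$ is a non-negative, 2-Lipschitz function of $\Pi_Vx$. By Markov's inequality, it is at most one at some point with $\|\Pi_Vx\|\le2\sqrt m$. Hence $\|h-\psi\|_2\le C$, and so $\|h-\psi\|_1\le\nu+C\nu^{1/2}$.

By Lemma~\ref{Lem:deriv} and \textbf{(B.2)}, every unit vector $w\in V$ satisfies $\max_\Omega|w^Tb_\Omega|\ge\lambda/4$. Choose $m$ of the slopes to span a parallelepiped of maximal volume. By Cramer's rule, every $b_\Omega$ is a combination of these with coefficients in $[-1,1]$. The matrix with these $m$ columns therefore has least singular value at least $\lambda/(4\sqrt m)$, and the conclusion follows by perturbation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:space}]
Call an $m$-dimensional subspace $S$ \emph{$\delta$-accurate} if $\|\Pi_S-\Pi_V\|\le\delta$. We build lists of subspaces that contain more and more accurate members, and then select one. All estimates use fresh blocks of $\{d/(\epsilon\lambda)\}^C$ observations. As in Proposition~\ref{Prop:split}, this makes the total failure probability at most $\epsilon$.

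\textbf{Part 1: An initial list}. Grow the tree with $\tau=(\lambda/C)^C$, and put $\nu=\tau^{\gamma/5}$. By~\eqref{Eq:bias}, the leaves with $v(\Omega)\le\nu^{1/2}$ have total probability at least $1-\nu^{1/2}$. For such a leaf, let $\ell_\Omega$ be a tangent plane at its barycentre. Lemma~\ref{Lem:interior}, applied to $h-\E_\Omega h$ in the isotropic coordinates of $\Pi_VX$ under $\P_\Omega$, gives
\[
\E_\Omega(h-\ell_\Omega)\le C\nu^{1/2},\qquad\Var_\Omega(b_\Omega^TX)\le C\nu.
\]
For each leaf, estimate $\Cov_\Omega X$ to within a factor of two in the semidefinite order. Let $E_\Omega$ be the span of the eigenvectors of the estimate with eigenvalues at most $\nu^{1/2}$. For the leaves above, $\dist(b_\Omega,E_\Omega)\le C\nu^{1/4}$.

The spaces $E_\Omega$ have bounded dimension. To see this, project $X$ onto a $k$-dimensional subspace of $E_\Omega$. The projection lies in a ball of radius $2k^{1/2}\nu^{1/4}$ with $\P_\Omega$-probability at least $1/2$. By \textbf{(F.1)}, $\tau^5/8\le C_k\nu^{k/4}$, which fails for $k=\lceil120/\gamma\rceil$.

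Take a $\nu^{1/4}$-net of the unit ball of each $E_\Omega$, and list the spans of all $m$-tuples of net points. This list has at most $\tau^{-C}$ members. By Lemma~\ref{Lem:span}, one of them is $\delta_0$-accurate, where $\delta_0=\nu^{1/5}$. By our choice of $\tau$, we can make $\delta_0$ smaller than any given $(\lambda/C)^C$.

\textbf{Part 2: Refinement}. Suppose that $S$ is $\delta$-accurate, where $\delta\le\delta_0$. Partition $\R^d$ according to the cube of side $\delta$, in a grid on $S$, that contains $\Pi_Sx$. In each cell with empirical probability at least $\delta^{m+1}$, let $\hat b_\Omega$ be the least squares slope of $Y$ on $X$. We show that some $m$ of these slopes span a $\delta^{5/4}$-accurate subspace.

Put $L=\log(1/\delta)$, and call a cell \emph{heavy} if $P(\Omega)\ge\delta^{m+1/20}$. By \textbf{(F.1)}, the other cells have total probability at most $\delta^{1/21}$. In a heavy cell, $\E_\Omega|w^TX|^4\le CL^4$ for every unit vector $w$.

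For a unit vector $w\in S^\perp$, the vector $(\Pi_SX/\delta,w^TX)$ has density at most $C\delta^{-1/20}$ under $\P_\Omega$. Its covariance matrix therefore has determinant at least $c\delta^{1/10}$. Its eigenvalues are at most $CL^2$, so the smallest is at least $\delta^{1/8}$. Thus, in a heavy cell,
\begin{equation}\label{Eq:cov}
\Var_\Omega(a^TX)\ge\delta^{1/8}\bigl(\delta^2\|\Pi_Sa\|^2+\|\Pi_S^\perp a\|^2\bigr)\qquad\text{for all }a\in\R^d.
\end{equation}
Let $x_\Omega$ be the barycentre, let $\rho=\delta L^2$, and let $V'=\Pi_S^\perp V$. For $x\in\Omega$,
\[
\|\Pi_V(x-x_\Omega)\|\le\sqrt m\,\delta+\delta\|\Pi_{V'}(x-x_\Omega)\|.
\]
As $\dim V'\le m$, \textbf{(F.1)} shows that $\P_\Omega(\|\Pi_V(X-x_\Omega)\|>\rho)\le\delta^{10}$ in a heavy cell.

For $u\in V$, let $\Lambda(u)$ be the average of $h(u+y)-h(u)$ over $\{y\in V:\|y\|\le4\rho\}$. Along a line parallel to $y$, the second difference $h(u+y)+h(u-y)-2h(u)$ is non-negative and integrates to at most $2\|y\|^2$. So \textbf{(F.1)} gives $\E\Lambda(\Pi_VX)\le C\rho^2$. If $\ell$ is a tangent plane at $u$, then $h-\ell$ is convex and non-negative. By the sub-mean-value property, $h-\ell\le2^m\Lambda(u)$ within distance $2\rho$ of $u$.

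Let $\mathcal G$ consist of the heavy cells with $\P_\Omega\{\Lambda(\Pi_VX)\le\delta^{7/4}\}\ge1/2$. By Markov's inequality, these have total probability at least $1-\delta^{1/22}$. In each $\Omega\in\mathcal G$, choose $x$ with $\Lambda(\Pi_Vx)\le\delta^{7/4}$ and $\|\Pi_V(x-x_\Omega)\|\le\rho$, and let $\ell_\Omega$ be a tangent plane at $x$. Outside an event of $\P_\Omega$-probability $\delta^{10}$, we have $h-\ell_\Omega\le2^m\delta^{7/4}$. Moreover, $h-\ell_\Omega\le2\|\Pi_V(X-x)\|$, which has bounded fourth moment under $\P_\Omega$. Hence
\[
\E_\Omega(h-\ell_\Omega)^2\le C\delta^{7/2}.
\]
Linear regression is an orthogonal projection. Allowing for sampling error, the vector $a=\hat b_\Omega-b_\Omega$ therefore satisfies $\Var_\Omega(a^TX)\le C\delta^{7/2}$. By~\eqref{Eq:cov}, $\|\Pi_Sa\|\le\delta^{1/2}$ and $\|\Pi_S^\perp a\|\le\delta^{3/2}$. Consequently,
\[
\|a\|\le2\delta^{1/2},\qquad\dist(\hat b_\Omega,V)\le\delta\|\Pi_Sa\|+\|\Pi_S^\perp a\|\le2\delta^{3/2}.
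\]
Lemma~\ref{Lem:span} now provides $m$ slopes whose span is accurate to $C\delta^{3/2}/\lambda\le\delta^{5/4}$.

\textbf{Part 3: Iteration and selection}. Put $\delta_{j+1}=\delta_j^{5/4}$. At stage $j$, replace each member of the list by all the $m$-dimensional spans produced in Part~2 with $\delta=\delta_j$. Stop at the first $J$ with $\delta_J\le(\epsilon\lambda/C)^2$. Stage $j$ multiplies the length of the list by at most $\delta_j^{-C}$, and $\prod_{j<J}\delta_j\ge\delta_J^4$. So the final list has length polynomial in $1/(\epsilon\lambda)$, and it has a $\delta_J$-accurate member.

Write $\delta=\delta_J$. For each $S$ in the list, partition $S$ into the grid cubes of side $\delta$ that lie within radius $1/\delta$, together with one outer cell. Let $h_S$ be the conditional expectation of $h$ given the cell containing $\Pi_SX$. We can estimate $\|h_S\|_2^2$ to within $\delta^2$, because by \textbf{(A.2)} cells with probability below a large power of $\delta$ may be ignored. Let $\hat V$ maximise the estimate.

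For the accurate member $S$, the Lipschitz property gives $\|h-h_S\|_2\le C\delta$. Since $\|h-h_S\|_2^2=\|h\|_2^2-\|h_S\|_2^2$ for every $S$, we also have $\|h-h_{\hat V}\|_2\le C\delta$. If $s=\|\Pi_{\hat V}-\Pi_V\|>0$, there is a unit vector $w\in(V+\hat V)\cap\hat V^\perp$ with $\|\Pi_Vw\|=s$. By \textbf{(B.2)}, and Lemma~\ref{Lem:deriv} with $\psi=h_{\hat V}$ and $\eta=0$,
\[
s\lambda\le\E|w^T\nabla h(X)|\le C\delta^{1/2}.
\]
Hence $s\le\epsilon$. Only the tree in Part~1 takes more than polynomial time, and it depends on $\lambda$ as stated.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm:hard}}

Let $\omega=2\sqrt{2\pi k}$, and let $\beta\in(0,1)$, with $1/\beta$ polynomially bounded in $k$. In the \emph{continuous learning with errors} problem, we observe independent pairs $(W,\Theta)$ with $W\sim N(0,I_k)$, and must decide between two hypotheses. Under the null, $\Theta$ is uniform on $[0,2\pi)$ and independent of $W$. Under the alternative,
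\[
\Theta=\omega w^TW+\zeta\pmod{2\pi},
\]
where $w$ is a fixed, uniformly random unit vector and $\zeta\sim N(0,2\pi\beta^2)$ is independent noise. Bruna \emph{et al.}\ (2021, Section~3.1) give a polynomial-time quantum reduction to this problem from $\mathrm{GapSVP}$ and $\mathrm{SIVP}$ in dimension $k$, with approximation factor $\tilde O(k/\beta)$. Our statement is their case $\gamma=2\sqrt k$, after rescaling.

For each class, we exhibit a model with $d\le k^2+1$ and bounded $\E h^4$. In this model $X$ can be generated from $W$ and, outside an event of exponentially small probability,
\begin{equation}\label{Eq:hard}
h(X)=h_0(X)+a\cos(\omega w^TW+\phi).
\end{equation}
Here $h_0(X)$ and $\phi$ are known, $\phi$ is independent of $W$, and $a\ge k^{-O(1)}$. Unused ridge functions are set to zero.

\begin{itemize}
\item \emph{Part (a), with a label 2 or 3.} Let $X=(W,W_0)$, where $W_0\sim N(0,1)$ is independent of $W$. Take the orthogonal indices $(w,1)$ and $(-w,1)$, with $f_1(t)=t+\omega^{-1}\cos(\omega t)$ and $f_2(t)=t$. After changing the signs of the indices if necessary, $f_1$ has label 2 or 3, and $f_2$ has any label. Then~\eqref{Eq:hard} holds with $h_0=2W_0$, $a=1/\omega$ and $\phi=\omega W_0$.

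\item \emph{Part (a), otherwise.} One label is in $\{4,5,6\}$ and another is in $\{7,8,9\}$. Let $X=W$, and let $t_0\ge k$ be a multiple of $2\pi/\omega$. Let $r(t)=\omega^{-2}\cos(\omega t)$ on $[-t_0,t_0]$, and let $r(t)=\omega^{-2}$ elsewhere. Let $q$ have derivative $1+t_0+\max\{-t_0,\min(t,t_0)\}$. Then $f_1=q+r$ is convex and increasing, and $f_2=-q$ is concave and decreasing. Take both indices equal to $w$, changing signs as the labels require. Then $h=r(w^TW)$.

\item \emph{Part (b).} Let $X=W$, and extend $\alpha_1=w$ to an orthonormal basis. Take $f_1(t)=\{t^2/2+\omega^{-2}\cos(\omega t)\}/k$, and $f_j(t)=t^2/(2k)$ for $j\ge2$. Then $h_0=\|W\|^2/(2k)$ and $a=1/(k\omega^2)$.

\item \emph{Part (c).} Both $w^TW$ and $(w^TW)^2$ are linear in $X$. Apply $f_1(t)=t^2/2+\omega^{-2}\cos(\omega t)$ to the first and $f_2(t)=-t/2$ to the second. Then $h_0=0$ and $a=\omega^{-2}$.
\end{itemize}

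Let $\xi\sim N(0,1)$ be independent noise, and choose an absolute constant $c_0>0$ such that $c_0\{h(X)+\xi\}$ has fourth moment at most one. Run the assumed algorithm, subject to its time bound, with $\epsilon=c_0^2a^2/100$ on the responses
\[
Y=c_0\{h_0(X)+a\cos(\Theta+\phi)+\xi\}.
\]
It uses $n=k^{O(1)}$ observations, and $n$ does not depend on $\beta$. Take $\beta=1/(kn)$. Under the alternative, the data are then within total variation distance $Cn\beta+o(1)=o(1)$ of a sample with responses $c_0\{h(X)+\xi\}$.

Now average the product of $\cos(\Theta+\phi)$ and the truncation of $\{\hat h(X)/c_0-h_0(X)\}/a$ to $[-1,1]$ over $k$ fresh pairs. Under the null, this product has conditional mean zero given $\hat h$. Under the alternative, with probability at least $2/3-o(1)$, its conditional mean is at least
\[
\E\cos^2(\omega w^TW+\phi)-1/10-o(1)\ge1/3.
\]
Comparing the average with $1/6$ distinguishes the hypotheses with advantage at least $2/3-o(1)$, in quasi-polynomial time. The reduction of Bruna \emph{et al.}\ completes the proof. \hfill$\Box$

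\section*{References}
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}\small
\item Bruna, J. and Hsu, D. (2025) Survey on algorithms for multi-index models. arXiv:2504.05426.
\item Bruna, J., Regev, O., Song, M. J. and Tang, Y. (2021) Continuous LWE. In \emph{Proc.\ STOC}. arXiv:2005.09595.
\item Carbery, A. and Wright, J. (2001) Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Mathematical Research Letters}, \textbf{8}, 233--248.
\item Cattaneo, M. D., Chandak, R. and Klusowski, J. M. (2024) Convergence rates of oblique regression trees for flexible function libraries. \emph{The Annals of Statistics}, \textbf{52}, 466--490.
\item Chandrasekaran, G., Klivans, A., Kontonis, V., Meka, R. and Stavropoulos, K. (2024) Smoothed analysis for learning concepts with low intrinsic dimension. In \emph{Proc.\ COLT}.
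\item Chen, Y. and Samworth, R. J. (2016) Generalized additive and index models with shape constraints. \emph{Journal of the Royal Statistical Society, Series B}, \textbf{78}, 729--754.
\item de la Vega, W. F., Karpinski, M., Kannan, R. and Vempala, S. (2005) Tensor decomposition and approximation schemes for constraint satisfaction problems. In \emph{Proc.\ STOC}.
\item Diakonikolas, I., Diakonikolas, J., Wang, P. and Zarifis, N. (2026) Learning positive linear combinations of ReLUs in fully polynomial time. arXiv:2610.32940.
\item Diakonikolas, I., Iakovidis, G., Kane, D. M. and Ren, L. (2025) Algorithms and SQ lower bounds for robustly learning real-valued multi-index models. arXiv:2505.21475.
\item Hristache, M., Juditsky, A., Polzehl, J. and Spokoiny, V. (2001) Structure adaptive approach for dimension reduction. \emph{The Annals of Statistics}, \textbf{29}, 1537--1566.
\item Kakade, S. M., Kalai, A., Kanade, V. and Shamir, O. (2011) Efficient learning of generalized linear and single index models with isotonic regression. In \emph{Advances in Neural Information Processing Systems}.
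\item Kalai, A. and Sastry, R. (2009) The Isotron algorithm: high-dimensional isotonic regression. In \emph{Proc.\ COLT}.
\item Kane, D. M., Klivans, A. and Meka, R. (2013) Learning halfspaces under log-concave densities: polynomial approximations and moment matching. In \emph{Proc.\ COLT}.
\item Kearns, M. and Mansour, Y. (1999) On the boosting ability of top-down decision tree learning algorithms. \emph{Journal of Computer and System Sciences}, \textbf{58}, 109--128.
\item Klartag, B. (2023) Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inveniendi Analytica}, Paper No.~4.
\item Li, J. and Liu, A. (2022) Clustering mixtures with almost optimal separation in polynomial time. In \emph{Proc.\ STOC}.
\item Li, K.-C. (1991) Sliced inverse regression for dimension reduction. \emph{Journal of the American Statistical Association}, \textbf{86}, 316--327.
\item Li, K.-C. (1992) On principal Hessian directions for data visualization and dimension reduction. \emph{Journal of the American Statistical Association}, \textbf{87}, 1025--1039.
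\item Lov\'asz, L. and Vempala, S. (2007) The geometry of logconcave functions and sampling algorithms. \emph{Random Structures \& Algorithms}, \textbf{30}, 307--358.
\item Song, M. J., Zadik, I. and Bruna, J. (2021) On the cryptographic hardness of learning single periodic neurons. In \emph{Advances in Neural Information Processing Systems}.
\item Vempala, S. (2010a) A random-sampling-based algorithm for learning intersections of halfspaces. \emph{Journal of the ACM}, \textbf{57}, Article~32.
\item Vempala, S. (2010b) Learning convex concepts from Gaussian distributions with PCA. In \emph{Proc.\ FOCS}.
\item Zheng, Z. (2026) Polynomial learning of positive ReLU networks under Gaussian inputs. arXiv:2610.25116.
\end{list}

\end{document}
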